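\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage[parfill]{parskip}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}^2}
\newcommand{\D}{\mathcal{D}}
\newcommand{\sym}{\operatorname{sym}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\step}[1]{\medskip\noindent\underline{Step #1.}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{The Nash--Kuiper theorem with convergent connections and a sharp rigidity threshold along a foliation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $(\Sigma,g)$ be a smooth compact surface. An isometric immersion of $\Sigma$ into $\R^3$ of class $C^{1,\alpha}$, $\alpha>\frac12$, is known to be a $C^1$ limit of smooth immersions whose induced metrics converge to $g$ in $C^1$. This fact underlies the conjecture that the exponent $\frac12$ separates flexibility from rigidity. We prove that every $C^1$ isometric immersion has the same property, even with convergence of the metrics in $C^{1,\gamma}$ for an absolute $\gamma>0$. Thus the Nash--Kuiper $h$-principle holds with uniform convergence of the Levi-Civita connections. We also determine the threshold for rigidity when regularity is measured along one foliation. A $C^1$ isometric immersion of a positively curved sphere is smooth and convex if its second derivative along the leaves is continuous. It need not be convex if that derivative is only bounded.
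\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

An immersion $u$ of a surface into $\R^3$ induces the metric $g_u:=du\cdot du$. The Levi-Civita connection involves one derivative of $g_u$ and is described by Cartan's equations. The curvature involves two derivatives and is tied to the shape of the image by Gauss's equation. We study how much of the shape is controlled by the connection alone.

We first recall the classical picture. Let $(\Sigma,g)$ be a smooth compact surface with Gaussian curvature $K_g$. An immersion is \emph{isometric} if $g_u=g$ and \emph{strictly short} if $g_u<g$. If $\Sigma=\Sph$ and $K_g>0$, a smooth isometric immersion is convex and unique up to rigid motion. In contrast, Nash \cite{nash} and Kuiper \cite{kuiper} showed that every strictly short immersion is a uniform limit of $C^1$ isometric immersions.

The range between these two regimes has been studied extensively. Rigidity holds in $C^{1,\alpha}$ for $\alpha>\frac23$ by Borisov \cite{borisov}; see also Conti -- De Lellis -- Sz\'ekelyhidi \cite{cds} and Pakzad \cite{pakzad}. Newell -- Nguyen \cite{nn} extended it to $C^1\cap W^{1+\frac23,3}$ by passing from Cartan's equations to Gauss's equation. Flexibility of discs holds for $\alpha<\frac13$ by Cao -- Hirsch -- Inauen \cite{chi}, following \cite{cds,dis}; see also \cite{inauen,il}. The conjectured threshold is $\frac12$; see \cite[\S3.5]{gromov} and \cite[Conjecture 2]{di}. The basic evidence is the estimate
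\begin{equation}\label{eq:cds}
\|g_{u*\varphi_\ell}-g\|_{C^1}=O(\ell^{2\alpha-1})
\end{equation}
of \cite{cds} for the mollifications of a $C^{1,\alpha}$ isometric immersion. For $\alpha>\frac12$ it shows that the Christoffel symbols converge, which is interpreted in \cite{cds} as a sign that the $h$-principle fails. Under suitable boundary conditions the connection does give an obstruction exactly at $\frac12$ \cite{ci,di}. Two questions arise.
\begin{enumerate}
\item Does approximation by smooth immersions with convergent connections restrict the shape of an isometric immersion?
\item Is there a scale of classical differentiability on which the passage from flexibility to rigidity can be located exactly?
\end{enumerate}

A simple example shows the difficulty in the first question. To shorten a flat cylinder along its axis, one corrugates it as a surface of revolution,
\[
u(x,t)=\big((1+\mu r(t/\mu))\cos x,\ (1+\mu r(t/\mu))\sin x,\ z(t)\big),\qquad |u_t|=1,
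\]
with $r$ periodic. The metric converges uniformly as $\mu\searrow0$. However, the $t$-derivative of $|u_x|^2$ is about $2r'$, and it can be small only if the cylinder is hardly shortened. In general, a corrugation of slope $a$ leaves an error of size $a|u_{xx}|$ in $C^1$, whatever its frequency.

Our first result nevertheless answers the first question in the negative.

\begin{theorem}\label{thm:main}
There is an absolute constant $\gamma>0$ with the following property. Let $(\Sigma,g)$ be a smooth compact surface, with or without boundary, and let $u\in C^1(\Sigma;\R^3)$ be an isometric immersion. Then there are smooth immersions $u_j:\Sigma\to\R^3$ such that
\[
u_j\to u\quad\text{in }C^1,\qquad g_{u_j}\to g\quad\text{in }C^{1,\gamma}.
\]
\end{theorem}

Embeddings form an open set in $C^1$, so the Nash--Kuiper theorem gives the following.

\begin{corollary}\label{cor:h}
Every strictly short immersion (respectively embedding) of $(\Sigma,g)$ into $\R^3$ is a uniform limit of smooth immersions (respectively embeddings) whose induced metrics converge to $g$ in $C^{1,\gamma}$. In particular, every smooth metric on a closed orientable surface is a $C^{1,\gamma}$ limit of metrics induced by smooth embeddings into $\R^3$.
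\end{corollary}

For instance, an arbitrarily small ball contains smooth spheres whose metrics and connections converge to those of the unit sphere. There are also smooth embedded tori whose metrics converge in $C^{1,\gamma}$ to a flat one. Each of these tori has $\int K^+\geq4\pi$, so Theorem \ref{thm:main} is false with $\gamma=1$.

For the second question, we measure regularity in one coordinate direction. In a chart $(x,t)$, we write $u_{xx}$ for the distributional second derivative along the leaves $\{t=\mathrm{const}\}$.

\begin{theorem}\label{thm:flex}
The following hold.
\begin{enumerate}[(i)]
\item Let $V\subset\R^2$ be a smooth bounded domain and $g$ a smooth metric on $\overline V$. Every smooth strictly short immersion (respectively embedding) of $\overline V$ into $\R^3$ is a uniform limit of $C^1$ isometric immersions (respectively embeddings) $u$ with $u_{xx}\in L^\infty(V)$.
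\item Let $g$ be a smooth metric on $\Sph$ with $K_g>0$, and let $(x,t)$ be coordinates on a nonempty open set $U\subset\Sph$. There is a nonconvex $C^1$ isometric embedding $u$ of $(\Sph,g)$ which is smooth outside a compact subset of $U$ and has $u_{xx}\in L^\infty_{loc}(U)$.
\end{enumerate}
\end{theorem}

Boundedness of $u_{xx}$ cannot be improved to continuity. Below, $\nu$ is the unit normal.

\begin{theorem}\label{thm:rigid}
Let $u$ be a $C^1$ isometric immersion of a smooth surface $(\Sigma,g)$ into $\R^3$.
\begin{enumerate}[(i)]
\item If $u_{xx}$ is continuous in a chart, then $u\in C^{1,\alpha}_{loc}$ on the set $\{u_{xx}\cdot\nu\neq0\}$, for every $\alpha<1$.
\item Suppose that $\Sigma$ is closed and connected, that $K_g\geq0$, and that all but finitely many points lie in a chart in which $u_{xx}$ is continuous. Then $\Sigma$ is a sphere. If $K_g>0$, then $u$ is a smooth convex embedding, and is therefore unique up to rigid motion.
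\end{enumerate}
\end{theorem}

Thus, for every positively curved sphere, $C^{1,1}$ regularity along the leaves is flexible and $C^2$ regularity along the leaves is rigid. Unlike the results of \cite{borisov,cds,nn,pakzad}, Theorem \ref{thm:rigid} assumes nothing beyond continuity of the transverse derivative $u_t$.

We do not decide the conjecture on the exponent $\frac12$. Theorem \ref{thm:main} shows that its rigid half cannot follow from the convergence in \eqref{eq:cds} alone. We are not aware of an earlier form of Corollary \ref{cor:h}, even with $C^1$ in place of $C^{1,\gamma}$. Our $\gamma$ is very small, and we have not tried to compute it.

We now describe the proofs. Suppose that $g-g_u=\sigma\,dt^2$, and let $k=u_{xx}\cdot\nu$. We use normal waves with frequency of order $\lambda$ in $x$, frequency $\lambda^2$ in $t$, and height of order $\lambda^{-2}$. To leading order, such a wave acts by
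\begin{equation}\label{eq:move}
(k,\sigma)\longmapsto\big(k-\varrho\cos\phi,\ \sigma-\tfrac14w\varrho^2+w\varrho k\cos\phi\big),
\end{equation}
where $\phi$ is the phase and the functions $\varrho$ and $w>0$ are at our disposal. The point $(|k|,\sigma)$ oscillates along a line of any prescribed negative slope, and also moves down. We take these lines tangent to a shrinking family of convex curves, in the spirit of the in-approximations of \cite{ms}. After finitely many waves, $\sigma$ is small except where the leaves are almost straight in the normal direction. There it can be absorbed cheaply. In this way $\sup|\sigma|$ decreases while $\sup|k|$ hardly grows. Iteration gives Theorem \ref{thm:flex}. It also makes the product $a|u_{xx}|$ from the example small, and one final corrugation gives Theorem \ref{thm:main}.

To control the other two components of the metric, we use the repeated integration by parts of Cao -- Hirsch -- Inauen \cite{chi} and the absorption of errors into amplitudes due to K\"all\'en \cite{kallen}. The passage from a quadratic model to immersions is an anisotropic version of the one in Inauen -- Lewicka \cite{il}. Theorem \ref{thm:rigid} rests on a compensated compactness identity, which yields a Campanato-type decay estimate on thin rectangles.

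In \S\ref{sec:prelim} we collect the results that we quote and a version of Kuiper's corrugation. The main construction and the proof of Theorem \ref{thm:flex} are in \S\ref{sec:flex}. Theorem \ref{thm:main} is proved in \S\ref{sec:conv}, and Theorem \ref{thm:rigid} in \S\ref{sec:rigid}.

\section{Preliminaries}\label{sec:prelim}

In a chart, inequalities such as $L^{-1}\leq g_u\leq L$ refer to the metric $dx^2+dt^2$. The size of a tensor is the largest size of its components.

\subsection{Quoted results}

We use the following facts.
\begin{enumerate}[(F1)]
\item A smooth strictly short immersion (respectively embedding) of a compact surface into $\R^3$ is a uniform limit of $C^1$ isometric immersions (respectively embeddings) \cite{kuiper,nash}.
\item A smooth metric on $\Sph$ with positive curvature has a smooth convex isometric embedding \cite{nirenberg,pogorelov}. Isometric closed convex surfaces are congruent \cite{pogorelov}.
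\item Let $u\in C^1\cap W^{1+\frac23,3}_{loc}$ be an isometric embedding of a smooth metric with $K_g\geq0$, whose image is the graph of $f$. Then, locally, $|Df(A)|\leq\int_AK_g(1+|Df|^2)^2$ for open sets $A$ in the domain of $f$ \cite[Theorem 1.3 and Proposition 5.12]{nn}.
\end{enumerate}

We also need the usual criterion for preserving injectivity.

\begin{lemma}\label{lem:emb}
Let $u$ be a $C^1$ embedding of a compact surface. There is $\epsilon>0$ such that every $C^1$ map $v$ with $|v-u|\leq\epsilon$ and $|dv(\xi)-du(\xi)|\leq\frac12|du(\xi)|$ for all $\xi$ is an embedding.
\end{lemma}

\begin{proof}
Otherwise there are such maps $v_j\to u$ and points $p_j\neq q_j$ with $v_j(p_j)=v_j(q_j)$. Along a subsequence, $p_j$ and $q_j$ tend to the same point $p$. Integrating along the segment between them in a convex chart gives $|du_p(p_j-q_j)|\leq(\frac12+o(1))|du_p(p_j-q_j)|$, which is impossible.
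\end{proof}

\subsection{Kuiper's corrugation}

The next lemma shows that the error in the example of the introduction is the only one that matters in $C^1$.

\begin{lemma}\label{lem:kuiper}
There is an absolute constant $p$ such that the following holds, with $c,C>0$ depending only on $L$. Let $v:U\subset\R^2\to\R^3$ be smooth with $L^{-1}\leq g_v\leq L$, and let $\alpha\in C_c^\infty(U)$ with $|\alpha|\leq c$. Suppose that $B\geq1$ bounds the $C^4$ norms of $Dv$ and $\alpha$. For $0<\mu\leq1$ there is a smooth $\tilde v$, equal to $v$ outside $\supp\alpha$, such that
\begin{align*}
\|\tilde v-v\|_{C^1}&\leq C(\|\alpha\|_{C^0}+\mu B^p),\\
\|\mathcal E\|_{C^1}+\mu\|\mathcal E\|_{C^2}&\leq C(\|v_{xx}\|_{C^0}\|\alpha\|_{C^0}+\mu B^p),
\end{align*}
where $\mathcal E:=g_{\tilde v}-g_v-\alpha^2dt^2$.
\end{lemma}

\begin{proof}
Let $V$ be the component of $v_t$ orthogonal to $v_x$, and put $R=(|V|^2+\alpha^2)^{\frac12}$. Identify $v_x^\perp$ with $\mathbb C$ using the basis $(V/|V|,\nu)$. As in \cite[\S4]{cds}, there is a smooth function $\vartheta$ of $\alpha/|V|$, vanishing at $0$, such that the loop $\tilde V(\theta)=R\,e^{i\vartheta\sin\theta}$ has mean $V$. Let $W(x,t,\theta)$ be the primitive of $\tilde V-V$ with zero mean. Primes denote $\theta$-derivatives. Then $W\perp v_x$ and $|W|+|W'|+|W''|\leq C|\alpha|$.

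Set $\tilde v=v+\mu W+\mu^2Z$, evaluated at $\theta=t/\mu$, with $Z$ periodic of zero mean. The terms of order $\mu^0$ in $\mathcal E$ vanish. The coefficients of $\mu$ in $\mathcal E_{xx}$, $\mathcal E_{xt}$ and $\mathcal E_{tt}$ are
\[
-2v_{xx}\cdot W,\qquad v_x\cdot(W_t+Z')+W_x\cdot(v_t+W'),\qquad 2(v_t+W')\cdot(W_t+Z').
\]
Write $Z'=Av_x+Y$ with $Y\perp v_x$. Choose $A$ with zero mean so that the second coefficient does not depend on $\theta$. The third is then $2(F+\tilde V\cdot Y)$ with a known real function $F$. Take $Y=(z-F)\tilde V/R^2$, where $z\in\mathbb C$ is the mean of $F\tilde V/V$. Then $Y$ has zero mean and $F+\tilde V\cdot Y=\operatorname{Re}z$. Hence
\[
\mathcal E=-2\mu\,v_{xx}\cdot W\,dx^2+\mu\,\mathcal E_1(x,t)+\mu^2\mathcal E_2(x,t,t/\mu,\mu).
\]
Here $Z,\mathcal E_1,\mathcal E_2$ are polynomials in the first two derivatives of $(Dv,\alpha)$. Their coefficients are smooth functions of $(Dv,\alpha,\theta,\mu)$, which ranges over a compact set. The estimates follow.
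\end{proof}

\section{Flexibility along a foliation: Proof of Theorem \ref{thm:flex}}\label{sec:flex}

In \S\ref{sec:iter} we state the outcome of our iteration and deduce Theorem \ref{thm:flex}. In \S\ref{sec:wave} we realise the move \eqref{eq:move}. In \S\ref{sec:stage} we combine such moves to reduce the metric error, and in \S\ref{sec:proofiter} we iterate.

\subsection{The iteration and its consequences}\label{sec:iter}

Let $U\subset\R^2$ be bounded and open. A \emph{state} $(u,g;\ell,T,h)$ consists of a smooth immersion $u:U\to\R^3$, a smooth symmetric tensor $g$ such that the \emph{defect} $\D:=g-g_u$ has compact support, and three positive scales with $T\leq\ell$. We put
\[
a:=h/T,\qquad \kappa:=h/\ell^2,\qquad y=(y_1,y_2):=(x/\ell,t/T).
\]
Throughout this section $\partial$ denotes differentiation in $y$, and $D$ differentiation in $(x,t)$. The rescaled Hessian and defect are
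\[
H:=h^{-1}\partial^2u,\qquad (d_{11},d_{12},d_{22}):=h^{-2}(\ell^2\D_{xx},\ \ell T\D_{xt},\ T^2\D_{tt}).
\]
In particular, $u_{xx}=\kappa H_{11}$ and $\D_{tt}=a^2d_{22}$. We fix $M:=200$.

\begin{proposition}\label{prop:iter}
Let $\Omega\subset U$ be compact and nonempty, and let $L>2$. Let either $\eta_j=\frac1{20}$ for all $j\geq0$, or $\eta_j=(j+5)^{-2}$ for all $j\geq0$. There are constants $a_*,c_*,C_*>0$ and a smooth tensor $\mathcal R\geq0$, $\mathcal R\not\equiv0$, compactly supported in $U$, with the following property.

Let $0<a_0\leq a_*$, and let $u_0\in C^\infty(\overline U;\R^3)$ satisfy $2/L\leq g_{u_0}\leq L/2$. Let $\D_0$ be a smooth symmetric tensor supported in $\Omega$ with $|\D_0|\leq c_*a_0^2$. For every $\epsilon>0$ there are states $(u_j,g_j;\ell_j,T_j,h_j)$, with $\ell_j\to0$, such that:
\begin{enumerate}[(i)]
\item $u_j-u_0$ and $\D_j$ are supported in a fixed compact subset of $U$, and $u_j$ converges in $C^1$, with $|u_j-u_0|\leq\epsilon$ and $|Du_j-Du_0|\leq C_*a_0$;
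\item $g_j\to g_{u_0}+\D_0+a_0^2\mathcal R$ in $C^\infty(\overline U)$;
\item for each state, $H$, $d$ and their $y$-derivatives up to order $M$ are bounded by $2$;
\item $a_j=2^{-j}a_0$ and $\kappa_{j+1}=(1+3\eta_j)^2\kappa_j$. If $\eta_j=\frac1{20}$, then $T_j=q^jT_0$ with an absolute constant $q\in(0,1)$.
\end{enumerate}
\end{proposition}

The tensor $\mathcal R$ does not depend on $u_0$, $\D_0$, $a_0$ or $\epsilon$. It can therefore be subtracted from the metric in advance.

\begin{proof}[Proof of Theorem \ref{thm:flex}]
We use $\eta_j=(j+5)^{-2}$, so that $\kappa_j$ is bounded. By (iii), $|\D_j|\leq2a_j^2$ and $|(u_j)_{xx}|\leq2\kappa_j$. The limit $u$ of the $u_j$ thus satisfies
\[
g_u=g_{u_0}+\D_0+a_0^2\mathcal R,\qquad u_{xx}\in L^\infty(U).
\]
If $u_0$ is an embedding, then so is $u$ by Lemma \ref{lem:emb}, provided that $a_0$ is small in terms of $C_*$ and $L$, and $\epsilon$ is small in terms of $u_0$.

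For (i), extend $g$ and the given map $\underline u$ to the closure of a slightly larger domain $U$, keeping their properties. Let $\Omega\subset U$ be a compact neighbourhood of $\overline V$. Fix $L$ large, and $a_0$ so small that $\underline u$ is strictly short for $g':=g-a_0^2\mathcal R$. By (F1) and smoothing, there is a smooth immersion (respectively embedding) $u_0$, as close to $\underline u$ as we like, with $|g'-g_{u_0}|\leq c_*a_0^2$. Take $\D_0=\psi(g'-g_{u_0})$, where $\psi$ is a cutoff supported in $\Omega$ and equal to $1$ on $V$. Then $g_u=g$ on $\overline V$.

For (ii), shrink $U$ to a relatively compact coordinate disc, and fix $\Omega$ and a large $L$. For small $a_0$, the metric $g'=g-a_0^2\mathcal R$ on $\Sph$ has positive curvature. Let $u_0$ be its smooth convex embedding from (F2), and take $\D_0=0$. We obtain isometric embeddings $u$ of $g$ which tend uniformly to $u_0$ as $\epsilon\searrow0$. Surface area is continuous on convex bodies, while $g$ has larger area than $g'$. So $u$ is not convex for small $\epsilon$.
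\end{proof}

\subsection{One wave}\label{sec:wave}

For a state, we write
\[
k:=H_{11}\cdot\nu,\qquad k^\top:=|H_{11}\times\nu|,\qquad \sigma:=d_{22}.
\]

\begin{definition}
Let $n\geq2$. A state is \emph{$n$-regular} if
\begin{gather*}
|H_{12}|,\ |H_{22}|,\ |\partial^jH|,\ |\partial^jd|\leq n^{-\frac18}\quad(1\leq j\leq M),\\
|d_{11}|,\ |d_{12}|\leq n^{-5},\qquad |\partial^MH|,\ |\partial^Md|\leq n^{-40}.
\end{gather*}
A function $\chi\in C_c^\infty(U;[0,1])$ is an \emph{$n$-cutoff} for the state if $\chi=1$ on the $2\ell$-neighbourhood of $\supp\D$, the distance from $\supp\chi$ to $\R^2\setminus U$ exceeds $2\ell$, and $|\partial^j\chi|\leq n^{-40}$ for $1\leq j\leq1000$.
\end{definition}

\begin{lemma}\label{lem:wave}
There are an absolute constant $C_0$ and, for each $L$, a constant $c_L>0$ such that the following holds. Let $P\geq2$ and $n\geq P^{C_0}$. Let $\zeta(y_1)$, $\mathsf r(k,\sigma)$ and $\mathsf w(k)$ be smooth functions with $C^{1000}$ norms at most $P$, with $\mathsf w\geq1/P$ and $\mathsf r(k,0)=0$. Assume that $\mathsf w$ is constant, or that $\supp\zeta$ is a locally finite disjoint union of intervals of length at most $n^4$. Consider an $n$-regular state with $|H_{11}|,|\sigma|\leq P$, and suppose that
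\begin{equation}\label{eq:side}
L^{-1}\leq g_u\leq L,\qquad a\leq c_Ln^{-60},\qquad \chi\text{ is an $n$-cutoff}.
\end{equation}
Then there is a smooth immersion $\tilde u$, equal to $u$ outside $\supp\chi$, such that
\begin{equation}\label{eq:incr}
|\tilde u-u|\leq n^{11}h,\qquad |D\tilde u-Du|\leq n^{11}a,
\end{equation}
and the state
\[
\big(\tilde u,\ g+n^{-4}(h/\ell)^2\chi^2dx^2;\ n^{-6}\ell,\ n^{-12}T,\ n^{-12}h\big)
\]
is $n^4$-regular. Moreover, put $\varrho=\zeta(y_1)\mathsf r(k,\sigma)$ and $w=\mathsf w(k)$. At each point there is $\theta\in[-1,1]$ such that the new state satisfies
\begin{equation}\label{eq:wave}
\tilde k=k-\varrho\theta,\qquad \tilde\sigma=\sigma-\tfrac14w\varrho^2+w\varrho k\theta,\qquad \tilde k^\top=k^\top,
\end{equation}
each up to an error of at most $n^{-\frac12}$.
\end{lemma}

The change of scales in the lemma preserves $a$ and $\kappa$.

\begin{proof}
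We work in the coordinates $y$ of the given state and put $\lambda=n^5$. We write $F=O(s)$ if $F$ and its derivatives are bounded by $P^Cs$. We write $F=O_\lambda(s)$ if $|\partial_1^i\partial_2^jF|\leq P^Cs\lambda^{i+2j}$. Here $C$ is absolute. The argument loses fewer than $200$ derivatives, so these bounds hold to order $M+2$ for everything built from mollified data. For terms that contain $u$ or $d$ directly, they are needed and asserted only to order $M$.

\step1 Mollification.

Let a bar denote convolution with a fixed smooth kernel which is supported in the unit disc and reproduces polynomials of degree at most $M+1$. Near $\supp\chi$ we have $\bar H,\bar d=O(1)$ and $\bar d_{11},\bar d_{12}=O(n^{-5})$. Taylor's formula gives
\begin{equation}\label{eq:moll}
d-\bar d,\quad H-\bar H,\quad h^{-1}\partial(u-\bar u)\ =\ O(n^{-40}).
\end{equation}
Also $|D\bar u-Du|\leq a$ and $\partial(D\bar u)=O(a)$. Hence $\bar u$ is an immersion if $c_L$ is small. Let $\bar\nu$ be its normal, and define tangent fields $\xi^1,\xi^2$ along $\bar u$ by $\xi^i\cdot\partial_j\bar u=h\delta^i_j$. Since $h/\ell\leq h/T=a$, a small enough $c_L$ gives
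\begin{equation}\label{eq:frame}
\partial\bar\nu,\ \xi^1,\ \xi^2=O(n^{-60}),\qquad |\bar\nu-\nu|\leq n^{-60}.
\end{equation}
Put $B=\bar H\cdot\bar\nu$, $\bar\varrho=\zeta\,\mathsf r(B_{11},\bar d_{22})$ and $\bar w=\mathsf w(\chi B_{11})$. Where $\chi=1$, the values of $B_{11},\bar\varrho,\bar w$ differ from those of $k,\varrho,w$ by at most $P^Cn^{-40}$. Elsewhere $\varrho=\bar\varrho=0$.

\step2 The waves.

Let $b=(2/\bar w)^{\frac14}$. If $\mathsf w$ is constant, put $\psi=by_1$. Otherwise, over each interval of $\supp\zeta$, put $\psi=\int b\,dy_1$, integrating from the left endpoint. In both cases $\partial_1\psi=b$ and $\partial_2\psi=O(n^4)$. Define
\[
\begin{aligned}
\phi_0&=\lambda\psi+\lambda^2y_2,&\qquad \phi_1&=n(y_1+y_2),&\qquad \phi_2&=2n(y_1-y_2),\\
A_0&=\lambda^{-2}b^{-2}\bar\varrho,& A_1&=n^{-3}\alpha_1,& A_2&=\tfrac12n^{-3}\alpha_2,
\end{aligned}
\]
with $\alpha_1,\alpha_2=O(1)$ to be chosen. Note that $\partial_1\phi_0=\lambda b$ and $\partial_2\phi_0=\lambda^2(1+O(n^{-1}))$. Set
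\[
f_0=A_0\cos\phi_0,\qquad f_*=A_1\cos\phi_1+A_2\cos\phi_2,\qquad f=f_0+f_*.
\]
The wave $f_0$ produces \eqref{eq:wave}, and $f_*$ removes $d_{11}$ and $d_{12}$. Consider the tensor
\begin{align*}
\mathcal Q&:=\partial f\otimes\partial f-2fB-2\sym\partial(f_0\,\partial f_*)\\
&\phantom{:}=\partial f_0\otimes\partial f_0+\partial f_*\otimes\partial f_*-2f_0\,\partial^2f_*-2fB.
\end{align*}
It is the sum of its non-oscillating part
\[
\mathcal M=\tfrac12\sum_{j=0}^2\big(A_j^2\,\partial\phi_j\otimes\partial\phi_j+\partial A_j\otimes\partial A_j\big)
\]
and of terms $\operatorname{Re}(Ee^{i\phi})$, where $\phi$ is one of $\phi_j$, $2\phi_j$ or $\phi_j\pm\phi_l$ with $j<l$.

\step3 The non-oscillating part.

We choose $\alpha_1,\alpha_2$ so that
\begin{equation}\label{eq:mean}
\mathcal M_{11}=\bar d_{11}+n^{-4}\chi^2+O(n^{-40}),\qquad \mathcal M_{12}=\bar d_{12}+O(n^{-40}).
\end{equation}
With $1$ in place of $\chi$ and no errors, these equations read
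\[
\alpha_{1,2}^2=1+n^4(G_{11}\pm G_{12}),\qquad G:=\bar d-\tfrac12A_0^2\,\partial\phi_0\otimes\partial\phi_0-\tfrac12\sum_{j=0}^2\partial A_j\otimes\partial A_j.
\]
The right-hand sides have the form $1+O(n^{-1})+n^{-2}Q_\pm(\partial\alpha)$, with fixed quadratic forms $Q_\pm$. Start from $\alpha_1=\alpha_2=1$, and repeatedly insert $\alpha$ on the right and take square roots. The successive differences are $O(n^{-1}),O(n^{-3}),\dots$, and we stop after twenty iterations. The resulting functions equal $1$ outside $\supp\bar d$. We multiply them by $\chi$, which equals $1$ near that set. Since $\partial\chi=O(n^{-40})$, we obtain \eqref{eq:mean}. We also have
\begin{equation}\label{eq:mean22}
\mathcal M_{22}=\tfrac14\bar w\bar\varrho^2+O(n^{-1}).
\end{equation}

\step4 The oscillating terms.

Suppose that a phase $\phi$ and a symmetric tensor $E$ satisfy
\[
(\partial_1\phi)^{\pm1}=O(\omega^{\pm1}),\quad \partial_2\phi=O(\omega\vartheta),\quad E_{11}=O(s\vartheta^{-2}),\quad E_{12}=O(s\vartheta^{-1}),\quad E_{22}=O(s),
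\]
for constants $\omega\geq n$, $\vartheta\geq1$ and $s\leq1$. For $F=O(r)$, the function
\[
\mathcal SF:=\sum_{j=0}^{49}\Big(-\frac1{i\partial_1\phi}\,\partial_1\Big)^j\frac{F}{i\partial_1\phi}=\frac F{i\partial_1\phi}+O(r\omega^{-2})
\]
satisfies $(i\partial_1\phi+\partial_1)\mathcal SF=F+O(r\omega^{-50})$. Define $c=(c_1,c_2)$ by
\[
c_1=-\tfrac12\mathcal SE_{11},\qquad c_2=-\mathcal S\big(E_{12}+(i\partial_2\phi+\partial_2)c_1\big).
\]
Then $c_1=O(s\vartheta^{-2}\omega^{-1})$ and $c_2=O(s\vartheta^{-1}\omega^{-1})$. With $\tau:=(-\partial_2\phi/\partial_1\phi,1)$, we get
\[
Ee^{i\phi}+2\sym\partial(ce^{i\phi})=\big(E(\tau,\tau)+O(s/\omega)\big)e^{i\phi}\,dy_2^2+O(n^{-50})e^{i\phi},
\]
and $E(\tau,\tau)=O(s)$. We apply this to each oscillating term of $\mathcal Q$.
\begin{itemize}
\item If $\phi$ does not involve $\phi_0$, take $\omega=n$, $\vartheta=1$, $s=n^{-3}$.
\item If $\phi=\phi_0\pm\phi_j$ with $j=1,2$, take $\omega=\vartheta=\lambda$, $s=n^{-1}$.
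\item If $\phi=2\phi_0$, take $\omega=\vartheta=\lambda$, $s=1$. Here $E=\frac12(iA_0\partial\phi_0+\partial A_0)^{\otimes2}$. Since $\tau\cdot\partial\phi_0=0$, we have $E(\tau,\tau)=O(\lambda^{-2})$.
\item If $\phi=\phi_0$, take $\omega=\vartheta=\lambda$, $s=1$. Here $E=-2A_0B$, and so $E(\tau,\tau)=-\bar w\bar\varrho B_{11}+O(n^{-1})$.
\end{itemize}
Let $v$ be the sum of $-f_0\,\partial f_*$ and all the fields $\operatorname{Re}(ce^{i\phi})$. Then $v=O_\lambda(1)$, both $v$ and $f$ are supported in $\supp\chi$, and
\begin{equation}\label{eq:model}
\begin{split}
\partial f\otimes\partial f&-2fB+2\sym\partial v\\
&=\mathcal M-\big(\bar w\bar\varrho B_{11}\cos\phi_0+O_\lambda(n^{-1})\big)dy_2^2+O_\lambda(n^{-40}).
\end{split}
\end{equation}

\step5 The new state.

Set $\tilde u=u+hZ$ with $Z=f\bar\nu+v_1\xi^1+v_2\xi^2$. As $\lambda^4=n^{20}$, \eqref{eq:frame} gives
\[
\partial^jZ=\partial^jf\;\bar\nu+O_\lambda(n^{-40}),\qquad j=0,1,2.
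\]
Since $f,\partial f=O_\lambda(1)$, this implies \eqref{eq:incr}. In particular, $\tilde u$ is an immersion and $|\tilde\nu-\nu|\leq n^{-40}$. Differentiating $Z\cdot\partial_i\bar u=hv_i$ gives $\partial_i\bar u\cdot\partial_jZ=h(\partial_jv_i-\bar H_{ij}\cdot Z)$. Together with \eqref{eq:moll}, this shows that in the coordinates $y$,
\[
h^{-2}(g_{\tilde u}-g_u)=\partial f\otimes\partial f-2fB+2\sym\partial v+O_\lambda(n^{-40}).
\]
Let $d'$ and $H'=H+\partial^2Z$ be the new defect and Hessian, still measured with the old scales. By \eqref{eq:moll} and \eqref{eq:mean}--\eqref{eq:model},
\begin{gather*}
d'_{11},\ d'_{12}=O_\lambda(n^{-40}),\qquad d'_{22}=\sigma-\tfrac14\bar w\bar\varrho^2+\bar w\bar\varrho B_{11}\cos\phi_0+O_\lambda(n^{-1}),\\
H'_{11}=H_{11}-\bar\varrho\cos\phi_0\,\bar\nu+O_\lambda(n^{-1}),\qquad H'_{12}=O_\lambda(\lambda),\qquad H'_{22}=O_\lambda(\lambda^2).
\end{gather*}
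With the new scales and $\Lambda=n\lambda$, the rescaled defect is $(\Lambda^2d'_{11},\Lambda d'_{12},d'_{22})$, and the rescaled Hessian is $(H'_{11},\Lambda^{-1}H'_{12},\Lambda^{-2}H'_{22})$. This gives \eqref{eq:wave} with $\theta=\cos\phi_0$, once $C_0$ is large.

All six entries are $O_\lambda(1)$. The new coordinates are $(\Lambda y_1,\Lambda^2y_2)$, so derivatives of order $j\leq M$ in these coordinates are bounded by $P^Cn^{-j}$. The first two entries of the defect are at most $P^Cn^{-28}$, and the last two entries of the Hessian are at most $P^Cn^{-1}$. The new state is therefore $n^4$-regular.
\end{proof}

\subsection{Reducing the defect without bending the leaves}\label{sec:stage}

We call a state \emph{normalised} if $|k|,k^\top,|\sigma|\leq1$. A \emph{wave} is an application of Lemma \ref{lem:wave}.

\begin{lemma}\label{lem:stage}
There is an absolute constant $C_1$ such that the following holds. Let $0<\eta\leq\frac1{20}$ and $m=\eta^{-C_1}$. A normalised $m^2$-regular state is turned into a normalised $m^3$-regular state by the following operations:
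\begin{enumerate}[(a)]
\item adding $a^2\chi^2dt^2$ to $g$, where $\chi$ is an $m^2$-cutoff;
\item a sequence of at most $m$ waves, whose data $\zeta,\mathsf r,\mathsf w$ and $n\in\{m,m^2\}$ depend only on $\eta$, provided that \eqref{eq:side} holds for each of them;
\item replacing $(\ell,T)$ by $(\ell/(1+3\eta),2T)$.
\end{enumerate}
These operations halve $a$ and multiply $\kappa$ by $(1+3\eta)^2$.
\end{lemma}

\begin{proof}
After (a), the state is $m$-regular and $0\leq\sigma\leq2$.

\step1 A family of convex curves.

Put $\beta=10^{-4}\eta$. Consider the convex functions of $z\in\R$
\[
F_0(z)=\max\Big\{\frac1{10}-\frac z{60},\ \frac8\eta\Big(1-\frac z\beta\Big)\Big\},\qquad F_1(z)=\max\Big\{F_0(z),\ 2+\frac{2(1-z)}\eta\Big\}.
\]
They agree for $z\leq\beta/2$ and for $1+\eta\leq z\leq6$. Let $S_0,S_1$ be their convolutions with an even nonnegative mollifier of radius $\beta/8$, and put $S_c=(1-c)S_0+cS_1$ for $0\leq c\leq1$. These functions are smooth and convex. On $[0,3]$ they satisfy
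\[
-\frac8{\eta\beta}\leq S_c'\leq-\frac1{60},\qquad \frac1{20}\leq S_0\leq S_1\leq\frac9\eta.
\]
Moreover, $S_1\geq2$ on $[0,1]$, $S_0\leq\frac1{10}$ on $[2\beta,3]$, and $S_0=S_1$ on $[0,3]\setminus I$, where $I:=[3\beta/8,1+2\eta]$. At present $\sigma\leq S_1(|k|)$. We shall lower $S_1$ to $S_0$.

Let $\varrho_0=\eta\beta/2000$ and $N=\lceil6480/(\eta\varrho_0^2)\rceil$. Choose $\mathsf r$ with $0\leq\mathsf r\leq\varrho_0$ such that
\begin{align*}
\mathsf r&=\varrho_0\quad\text{on }\mathcal A:=\{\beta/4\leq|k|\leq1+3\eta,\ \sigma\geq\tfrac1{40}\},\\
\mathsf r&=0\quad\text{outside }\{\beta/8<|k|<1+4\eta,\ \sigma>\tfrac1{80}\}.
\end{align*}
Choose $\mathsf w_c\geq\frac1{180}$ with $\mathsf w_c(k)=-S_c'(|k|)/|k|$ for $\beta/8\leq|k|\leq2$. These functions, and those in Step 3, can be chosen with $P$ a fixed power of $1/\eta$, and $P\geq10/\eta$. We fix $C_1$ so large that
\[
m\geq P^{C_0},\qquad (2N+1)\Big(1+\frac8{\eta\beta}\Big)m^{-\frac12}\leq\varrho_0.
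\]
We use $2N+1$ waves. The errors in \eqref{eq:wave} therefore change each of $k$, $k^\top$, $\sigma$ and $S_c(|k|)-\sigma$ by at most $\varrho_0$ in total.

\step2 Lowering the curve.

Consider a wave with data $\mathsf r,\mathsf w_c$ and $0\leq\zeta\leq1$, and ignore the errors for the moment. Where $\varrho\neq0$ we have $\varrho\leq|k|$, so $k$ keeps its sign. Then \eqref{eq:wave} becomes
\[
\tilde\sigma=\sigma-\tfrac14w\varrho^2+S_c'(|k|)\big(|\tilde k|-|k|\big).
\]
By convexity, at every point,
\begin{equation}\label{eq:gap}
S_c(|\tilde k|)-\tilde\sigma\ \geq\ S_c(|k|)-\sigma+\frac{\varrho^2}{720}.
\end{equation}
Also $|\tilde k-k|\leq\varrho_0$ and $|\tilde\sigma-\sigma|\leq\frac54|S_c'|\varrho_0\leq\frac1{200}$. In view of the support of $\mathsf r$, and now including the errors, the bounds $|k|\leq1+4\eta+2\varrho_0$ and $\sigma\geq-\varrho_0$ persist.

For $c=1,1-\frac1N,\dots,\frac1N$ in turn, we apply two such waves. Fix a $2$-periodic cutoff $\zeta_0$, equal to $1$ on $[0,1]$ and supported in $[-\frac14,\frac54]+2\mathbb Z$. The first wave has $n=m$ and $\zeta=\zeta_0$. The second has $n=m^2$ and, in its own coordinates, $\zeta(y_1)=\zeta_0(m^{-6}y_1-1)$. Its intervals have length at most $\frac32m^6\leq n^4$. Each wave leaves a state regular enough for the next one.

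Every point has $\zeta=1$ in at least one wave of the pair. There are two cases.
\begin{itemize}
\item If $(k,\sigma)\in\mathcal A$ before that wave, then \eqref{eq:gap} gains $\varrho_0^2/720\geq S_c-S_{c-1/N}$.
\item Otherwise, after the pair, either $|k|\notin I$, where $S_c=S_{c-1/N}$, or $\sigma\leq\frac1{20}\leq S_0(|k|)$.
\end{itemize}
In both cases the pair improves the bound $\sigma\leq S_c(|k|)$ to $\sigma\leq S_{c-1/N}(|k|)$, up to the accumulated errors. After $N$ pairs,
\[
-\varrho_0\leq\sigma\leq S_0(|k|)+\varrho_0\leq10/\eta.
\]
In particular, $|k|\leq2\beta$ wherever $\sigma\geq\frac18$.

\step3 Absorbing the defect where $k$ is small.

We apply one more wave, with $n=m$, $\zeta=1$, $\mathsf w=40/\eta$ and
\[
\mathsf r(k,\sigma)=\psi(\sigma)\sqrt{\tfrac\eta{10}\big(\sigma-\tfrac1{10}\big)}.
\]
Here $\psi$ is a cutoff supported in $[\frac18,\frac{11}\eta]$ and equal to $1$ on $[\frac15,\frac{10}\eta]$. Where $\varrho\neq0$, we have $\varrho\leq1$, $|k|\leq2\beta$, and
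\[
\tfrac1{10}\leq\sigma-\tfrac14w\varrho^2\leq\tfrac15,\qquad |w\varrho k|\leq80\beta/\eta<\tfrac1{100}.
\]
Where $\varrho=0$, we have $\sigma\leq\frac15$. Hence, after this wave, $|\sigma|\leq\frac14$ and $|k|,k^\top\leq1+5\eta$ everywhere.

Operation (c) multiplies $\sigma$ by $4$ and divides $k$ and $k^\top$ by $(1+3\eta)^2$, so the final state is normalised. It changes the regularity bounds by at most an absolute factor. Thus $m^4$-regularity becomes $m^3$-regularity if $C_1$ is large. The condition $T\leq\ell$ persists, since each wave divides $T/\ell$ by $n^6$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:iter}}\label{sec:proofiter}

\begin{proof}
Let $m_j=\eta_j^{-C_1}$ and $c_*=m_0^{-10}$. We start from the state
\[
(u_0,\ g_{u_0}+\D_0;\ \ell_0,\ \ell_0,\ a_0\ell_0).
\]
Here $d=a_0^{-2}\D_0$ and $H=(\ell_0/a_0)D^2u_0$. So this state is normalised and $m_0^2$-regular when $\ell_0$ is small. We apply Lemma \ref{lem:stage} with $\eta_0,\eta_1,\dots$ in turn. This is consistent because $m_{j+1}^2\leq m_j^3$. The state after $j$ such stages is $(u_j,g_j;\ell_j,T_j,h_j)$, and it satisfies (iii) and (iv). It remains to choose the cutoffs, check \eqref{eq:side}, and prove (i) and (ii).

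The numbers $m_j$ grow at most polynomially, and $a_j=2^{-j}a_0$. So $a_j\leq c_Lm_j^{-120}$ for all $j$ if $a_*$ is small. By \eqref{eq:incr}, the changes in $Du$ add up to at most $\sum_jm_j^{23}a_j=:C_*a_0$. For small $a_*$ this keeps $L^{-1}\leq g_u\leq L$ throughout. The changes in $u$ add up to at most $C_*a_0\ell_0$, which is less than $\epsilon$ for small $\ell_0$.

Number all waves and all operations of type (a) consecutively by $i=0,1,\dots$. Fix $r>0$ such that the closed $2r$-neighbourhood of $\Omega$ lies in $U$. Let $\Omega_i$ be the closed neighbourhood of $\Omega$ of radius $ri/(i+1)$. Choose cutoffs $\chi_i$, equal to $1$ on $\Omega_{2i+1}$ and supported in $\Omega_{2i+2}$, with $\|\chi_i\|_{C^l}\leq C_l(1+i)^{2l}$ for all $l$. We use $\chi_i$ in operation $i$. Before that operation, the defect is supported in $\Omega_{2i}$ and $\ell\leq2^{1-i}\ell_0$. The current $m_j$ is at most polynomial in $i$. Hence every $\chi_i$ is an $m_j^2$-cutoff once $\ell_0$ is small. This proves \eqref{eq:side} and (i).

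Operation $i$, in stage $j$, adds to $g$ the tensor $a_0^2t_i\chi_i^2dx^2$ or $a_0^2t_i\chi_i^2dt^2$. Here $0<t_i\leq4^{-j}$ depends only on $i$ and the sequence $(\eta_j)$. Since $i$ is at most polynomial in $j$, these tensors are summable in every $C^l$. Their sum defines $a_0^2\mathcal R$, and (ii) follows.
\end{proof}

\section{Convergence of the connections: Proof of Theorem \ref{thm:main}}\label{sec:conv}

We now stop the iteration at a late stage and remove the remaining defect by Lemma \ref{lem:kuiper}. This gives the following local statement.

\begin{proposition}\label{prop:local}
There is an absolute constant $\gamma>0$ such that the following holds. In the setting of Proposition \ref{prop:iter} with $\eta_j=\frac1{20}$, for every $\epsilon>0$ there is a smooth $\tilde u$, equal to $u_0$ outside a compact subset of $U$, such that
\[
\|\tilde u-u_0\|_{C^1}\leq C_*a_0+\epsilon,\qquad \|g_{\tilde u}-g_{u_0}-\D_0-a_0^2\mathcal R\|_{C^{1,\gamma}}\leq\epsilon.
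\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose first that $\Sigma$ is closed. Fix finitely many relatively compact charts $U_i$ and a subordinate partition of unity $\psi_i$. Put $\Omega_i=\supp\psi_i$, and choose $L$ with $4/L\leq g\leq L/4$ in every chart. These choices fix the constants and the tensors $\mathcal R_i$ of Proposition \ref{prop:iter}.

Given a small $a_0$, choose a smooth $v$ with $\|v-u\|_{C^1}\leq a_0$ and $|g-g_v|\leq c_*a_0^2$ in every chart. Starting from $v$, apply Proposition \ref{prop:local} in each $U_i$ in turn, with $\D_0=\psi_i(g-g_v)$ and $\epsilon=a_0^2$. All the intermediate maps are within $Ca_0$ of $u$ in $C^1$, so their metrics satisfy the required bounds. The metric of the final map differs from $g+a_0^2\sum_i\mathcal R_i$, and hence from $g$, by at most $Ca_0^2$ in $C^{1,\gamma}$. Now let $a_0\searrow0$.

If $\Sigma$ has a boundary, first extend $u$ to a $C^1$ immersion of a slightly larger surface. Take the charts in its interior, with $\sum\psi_i=1$ on $\Sigma$ and $4/L\leq g_u\leq L/4$. Extend $g-g_v$ from $\Sigma$ to a smooth tensor with comparable supremum norm, and argue as before.
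\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:local}]
Take the states of Proposition \ref{prop:iter}, with $\epsilon/2$ in place of $\epsilon$. We consider a large $j$ and drop this index. Constants may depend on $u_0$ and the initial scales, but not on $j$. By (iv),
\begin{equation}\label{eq:delta}
\delta:=\kappa a=\frac{h^2}{\ell^2T}\leq C\Big(\frac23\Big)^j.
\end{equation}
Write $F=O_*(s)$ if $F$ and its $y$-derivatives are bounded by $Cs$. Only a few of the $M$ available derivatives will be used. By (iii),
\[
\D_{xx}=O_*(\delta T),\qquad \D_{xt}=O_*(\delta\ell),\qquad \D_{tt}=O_*(a^2).
\]
Call $F$ \emph{negligible} if $F,F_x,F_t=O_*(\delta)$. A compactly supported negligible function has $\|F\|_{C^{1,\gamma}}\leq C\delta T^{-\gamma}$. Functions that are $O_*(\delta T)$ are negligible. Since $\delta\ell^2=a^2T$, so is the product of two functions that are $O_*(\delta\ell)$. Note also that $\delta\ell\leq a^2$.

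\step1 Removing $\D_{xt}$ by a change of coordinates.

Let $\varphi_\ell$ be a standard mollifier of radius $\ell$ in the variable $t$ alone. Then $\D_{xt}*\varphi_\ell$ is negligible. Let $\Psi_\ell$ be the Heaviside function minus $\int_{-\infty}^t\varphi_\ell$. It is bounded by $1$ and supported in $[-\ell,\ell]$. Put
\[
X=\frac{\D_{xt}*\Psi_\ell}{g_{xx}},\qquad \Phi(x,t)=(x+X,t),\qquad v=u\circ\Phi.
\]
Then $(g_{xx}X)_t=\D_{xt}-\D_{xt}*\varphi_\ell$. The tensors $g=g_j$ are bounded in $C^\infty$, so $X=O_*(\delta\ell^2)$ and $X_x,X_t=O_*(\delta\ell)$. Consequently
\[
X,\qquad X_x,\qquad g\circ\Phi-g,\qquad g_{xx}X_t-\D_{xt}
\]
are negligible. For large $j$, the map $\Phi$ is a compactly supported diffeomorphism of $U$. Moreover, $F\circ\Phi-F=O_*(s\delta\ell)$ whenever $F=O_*(s)$.

Let $G$ be the matrix $(g-\D)\circ\Phi$. The components of $g_v$ are
\[
(1+X_x)^2G_{xx},\qquad (1+X_x)(G_{xt}+G_{xx}X_t),\qquad G_{tt}+2G_{xt}X_t+G_{xx}X_t^2.
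\]
Up to negligible terms, the first equals $g_{xx}$. The second equals $g_{xt}-\D_{xt}+g_{xx}X_t$ up to such terms, and hence $g_{xt}$. The third is $g_{tt}+O_*(a^2)$. Therefore
\[
g-g_v=s\,dt^2+\mathcal N,\qquad s=O_*(a^2),\qquad \mathcal N\text{ negligible},
\]
and both $s$ and $\mathcal N$ are supported in a fixed compact subset of $U$. Furthermore, $Dv=O_*(1)$ and $|v_{xx}|\leq C(\kappa+\delta)\leq C\kappa$.

\step2 The final corrugation.

Fix a cutoff $\chi\in C_c^\infty(U)$ equal to $1$ on that compact set, and a constant $C_2$ with $|s|\leq(C_2-1)a^2$. Put $\alpha=\chi\sqrt{s+C_2a^2}$. Then $\alpha=O_*(a)$ and $\alpha^2=s+C_2a^2\chi^2$. Let $\tilde u$ be the map given by Lemma \ref{lem:kuiper} with $B=CT^{-4}$ and $\mu=T^{4p+1}$. Interpolation between $C^1$ and $C^2$ gives
\[
\|g_{\tilde u}-g_j\|_{C^{1,\gamma}}\leq C(\delta+T)\,T^{-(4p+1)\gamma}+Ca^2.
\]
Recall \eqref{eq:delta} and $T=q^jT_0$. The right-hand side tends to zero as $j\to\infty$, provided that
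\[
q^{-(4p+1)\gamma}\max\{\tfrac23,q\}<1.
\]
This fixes an absolute $\gamma>0$. The estimate for the metric now follows from Proposition \ref{prop:iter}(ii). The estimate for the map follows from Proposition \ref{prop:iter}(i), since $\Phi\to\mathrm{id}$ and $\tilde u-v\to0$ in $C^1$.
\end{proof}

\section{Rigidity along a foliation: Proof of Theorem \ref{thm:rigid}}\label{sec:rigid}

In \S\ref{sec:model} we prove an estimate on the unit square. In \S\ref{sec:reg} we apply it on shrinking rectangles to obtain part (i). Part (ii) is deduced in \S\ref{sec:global}.

\subsection{A compensated compactness estimate}\label{sec:model}

\begin{lemma}\label{lem:cc}
Let $f,v\in C^1([-1,1]^2)$ have continuous derivatives $f_{xx},v_{xx}$. Suppose that
\[
\|f_t\|_{L^2}+\|f_{xx}\|_{L^\infty}\leq A,\qquad \|v_{xx}-f_t\|_{L^2}+\|v_t\|_{L^1}\leq A\delta,
\]
where $\delta\leq1$. Then $B(x):=\frac12(f(x,1)-f(x,-1))$ satisfies $|B'|\leq CA$, and
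\[
\|f_t-B\|_{L^2(\{|x|\leq\frac12\})}\leq\omega(\delta),
\]
where $\omega$ depends only on $A$ and $\omega(\delta)\to0$ as $\delta\searrow0$.
\end{lemma}

\begin{proof}
The bound on $B'$ follows from $\|B\|_{L^2}\leq A$ and $|B''|\leq A$. Subtract $f(x,-1)+(t+1)B(x)$ from $f$, and subtract from $v$ its average in $t$. This subtracts from $v_{xx}-f_t$ its average in $t$, so the hypotheses persist with $CA$ in place of $A$. Now $f=0$ for $t=\pm1$, and $\|v(\cdot,t)\|_{L^1}\leq C\delta$ for every $t$. Interpolation in $x$ gives, for every $\epsilon>0$,
\[
\|v\|_{L^2}+\|v_x\|_{L^2}\leq\epsilon\|v_{xx}\|_{L^2}+C_\epsilon\delta\leq C\epsilon+C_\epsilon\delta.
\]
Let $\psi(x)\geq0$ be a cutoff supported in $(-1,1)$ and equal to $1$ on $[-\frac12,\frac12]$. Then
\[
\int f_t\,(\psi v)_{xx}=-\int\psi f_{xx}v_t.
\]
To see this, mollify $f$ in $x$, integrate by parts twice in $x$ and once in $t$, and pass to the limit. It follows that
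\[
\int\psi f_t^2=\int\psi f_t(f_t-v_{xx})-\int\psi f_{xx}v_t-\int f_t(2\psi'v_x+\psi''v)\leq C\epsilon+C_\epsilon\delta.\qedhere
\]
\end{proof}

\subsection{Regularity where the leaves are curved}\label{sec:reg}

\begin{proof}[Proof of Theorem \ref{thm:rigid}(i)]
We work near a point where $k:=u_{xx}\cdot\nu\neq0$. Replace $x$ by a coordinate that is constant on the orthogonal trajectories of the leaves. This preserves the hypotheses and gives $g=E\,dx^2+G\,dt^2$. Let $e_1=u_x/\sqrt E$, $e_2=u_t/\sqrt G$ and $\nu=e_1\times e_2$. The identity
\[
u_{xx}\cdot u_t=(u_x\cdot u_t)_x-\tfrac12(|u_x|^2)_t
\]
holds for mollifications of $u$, and hence for $u$ in the sense of distributions. Thus $u_{xx}\cdot u_t=-\frac12E_t$, and
\begin{equation}\label{eq:gaussformula}
u_{xx}=\Gamma_1e_1+\Gamma_2e_2+k\nu
\end{equation}
with smooth $\Gamma_1,\Gamma_2$.

Fix $\beta\in(0,1)$. Below, $C$ and $O(\cdot)$ denote pointwise bounds that depend only on $g$ and on local bounds for $|u_{xx}|$ and $1/|k|$. For a small $\delta$ to be chosen, we restrict to a neighbourhood in which $u_{xx}$, $e_2$, $k$ and $\sqrt G$ oscillate by at most $\delta$. Let $Q$ be a rectangle $\{|x-x_0|\leq\ell,\ |t-t_0|\leq T\}$ in this neighbourhood, with centre $z_0$. Denote by $\mathcal X(Q)$ the root mean square deviation of $e_2$ from its mean over $Q$.

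We claim that $\vartheta\in(0,\frac12)$ and $\delta$ can be chosen so that the following holds. If
\begin{equation}\label{eq:hyp}
\mathcal X(Q)\leq a\leq1,\qquad aT=\delta\ell^2,\qquad \ell\leq\delta a,
\end{equation}
then $e_1$ oscillates by at most $C\ell$ on $Q$, and $\mathcal X(Q')\leq\vartheta^\beta a$. Here $Q'$ is the concentric rectangle with half-sides $\vartheta\ell$ and $\vartheta^{2-\beta}T$.

\step1 The oscillation of $e_1$.

Note that $T\leq\ell$. Let $\bar e$ be the mean of $e_2$ over $Q$. For $t,t'\in[t_0-T,t_0+T]$, consider
\[
x\mapsto u(x,t)-u(x,t')-(t-t')\sqrt{G(z_0)}\,\bar e.
\]
Its root mean square is at most $CT(a+\ell)\leq C\ell^2$, and its second derivative is bounded. So its first derivative is $O(\ell)$. Together with the bound on $u_{xx}$, this shows that $u_x$ and $e_1$ oscillate by $O(\ell)$ on $Q$.

\step2 The decay of $\mathcal X$.

Let $(\mathbf i,\mathbf j,\mathbf k)$ be the frame $(e_1,e_2,\nu)$ at a point of $Q$ where $|e_2-\bar e|\leq a$, and put $q=e_2\cdot\mathbf k$. Then $|q|\leq\delta$, and $q$ has root mean square at most $2a$. By Step 1,
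\begin{equation}\label{eq:components}
e_1\cdot\mathbf j,\ e_2\cdot\mathbf i=O(\ell),\qquad e_2\cdot\mathbf j=\sqrt{1-q^2}+O(\ell^2),\qquad \nu\cdot\mathbf j=-q+O(\ell).
\end{equation}
Define
\begin{align*}
f&=u\cdot\mathbf k-\tfrac12\big(u_{xx}(z_0)\cdot\mathbf k\big)(x-x_0)^2,\\
v&=u\cdot\mathbf j-\int_{t_0}^t\sqrt G\,dt'-\tfrac12\Gamma_2(z_0)(x-x_0)^2,
\end{align*}
and let $\mu=k(z_0)/\sqrt{G(z_0)}$. By \eqref{eq:gaussformula} and \eqref{eq:components},
\[
f_t=\sqrt G\,q,\qquad |f_{xx}|\leq\delta,\qquad v_t=O(q^2+\ell^2),\qquad v_{xx}=-\mu f_t+O(\delta|q|+\ell).
\]
Rescale $Q$ to $[-1,1]^2$. By \eqref{eq:hyp}, the functions $f/(aT)$ and $-v/(\mu a\ell^2)$ satisfy the hypotheses of Lemma \ref{lem:cc} with $A\leq C$. By \eqref{eq:components}, $e_2$ is a Lipschitz function of $f_t$ up to an error $O(\ell)=O(\delta a)$. Hence
\[
\mathcal X(Q')\leq Ca\big(\vartheta+\vartheta^{-\frac32}\omega(\delta)+\delta\big).
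\]
We choose $\vartheta$ with $C\vartheta\leq\frac12\vartheta^\beta$, and then $\delta$ small. This proves the claim.

\step3 Iteration.

For a small $\ell_0\leq\delta$, put
\[
\ell_j=\vartheta^j\ell_0,\qquad a_j=\vartheta^{\beta j},\qquad T_j=\delta\ell_0^2\,\vartheta^{(2-\beta)j}.
\]
Then \eqref{eq:hyp} holds for $j=0$, and by the claim for all $j$. This is uniform over centres in a smaller neighbourhood. The means of $e_2$ over consecutive rectangles differ by $O(a_j)$, where constants now depend on $\vartheta$. So the $j$-th mean is within $O(a_j)$ of the value at the centre.

If $|z-z'|\leq T_j$, the $j$-th rectangles about $z$ and $z'$ share at least a quarter of their area. Hence $|e_2(z)-e_2(z')|\leq Ca_j$. The same bound holds for $e_1$ by Step 1. Thus $Du$ is H\"older continuous with exponent $\beta/(2-\beta)$, which tends to $1$ as $\beta\nearrow1$.
\end{proof}

\subsection{Closed surfaces}\label{sec:global}

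We conclude with the total curvature argument of Chern and Lashof \cite{cl}. Points where $u_{xx}\cdot\nu=0$ turn out to play no role in it.

\begin{proof}[Proof of Theorem \ref{thm:rigid}(ii)]
Let $\mathcal O\subset\Sigma$ be the open set on which $u$ is locally $C^{1,\frac34}$, and hence locally $W^{1+\frac23,3}$. Near any point of $\mathcal O$, write the surface as the graph of a function $f$ over its tangent plane, with $|Df|\leq\epsilon$. The map from $Df$ to $\nu$ does not increase area. So (F3) and outer regularity give $\mathcal H^2(\nu(A))\leq(1+\epsilon^2)^{\frac32}\int_AK_g\,dvol_g$ for Borel sets $A$ near that point. Partitioning $A$ and letting $\epsilon\searrow0$, we obtain
\begin{equation}\label{eq:area}
\mathcal H^2(\nu(A))\leq\int_AK_g\,dvol_g
\end{equation}
for every Borel set $A\subset\mathcal O$ and every Borel choice of the sign of $\nu$.

Let $\mathcal B$ be the convex hull of $u(\Sigma)$. It has nonempty interior, because a closed surface cannot be immersed in a plane. Let $\mathcal C=u^{-1}(\partial\mathcal B)$. At each point of $\mathcal C$, the tangent plane is the only supporting plane. We choose $\nu$ on $\mathcal C$ to be the outer normal.

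The support function $p$ of $\mathcal B$ is convex and homogeneous. By Alexandrov's theorem, it is twice differentiable at almost every $e\in\Sph$. Take such an $e$, and let $z\in\mathcal C$ maximise $u\cdot e$, so that $\nu(z)=e$. Then $p(e+w)\leq(e+w)\cdot u(z)+C|w|^2$ for small $w$. The choice $w=(u(z')-u(z))/2C$ gives
\[
e\cdot(u(z')-u(z))\leq-\frac1{4C}|u(z')-u(z)|^2\qquad\text{for }z'\text{ near }z.
\]
Unless $z$ is one of the finitely many exceptional points, this forces $u_{xx}(z)\cdot e<0$. Then $z\in\mathcal O$ by part (i). Thus $\nu(\mathcal C\cap\mathcal O)$ has full measure in $\Sph$. By \eqref{eq:area} and the Gauss--Bonnet theorem,
\[
4\pi\leq\int_{\mathcal C}K_g\,dvol_g\leq\int_\Sigma K_g\,dvol_g=2\pi\chi(\Sigma).
\]
So $\Sigma$ is a sphere and equality holds throughout.

If $K_g>0$, the closed set $\mathcal C$ has full measure, and therefore $\mathcal C=\Sigma$. The map $u:\Sigma\to\partial\mathcal B$ is locally injective, hence a covering, hence a homeomorphism. Thus $\partial\mathcal B$ is a closed convex surface isometric to $(\Sigma,g)$. By (F2), it is congruent to the smooth convex embedding of $g$. Finally, $u$ is an isometry between smooth Riemannian surfaces, so it is smooth.
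\end{proof}

\end{document}
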